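\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Question}[Thm]{Question}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\irr}{\operatorname{irr}}
\newcommand{\sirr}{\operatorname{stab.irr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\mbA}{\mathbb{A}}
\newcommand{\mbC}{\mathbb{C}}
\newcommand{\mbF}{\mathbb{F}}
\newcommand{\mbP}{\mathbb{P}}
\newcommand{\mbQ}{\mathbb{Q}}
\newcommand{\mbZ}{\mathbb{Z}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcK}{\mathcal{K}}
\newcommand{\mcO}{\mathcal{O}}
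\newcommand{\mcX}{\mathcal{X}}
\newcommand{\sfF}{\mathsf{F}}
\newcommand{\sfV}{\mathsf{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ratmap}{\dashrightarrow}

\title[Superpolynomial degrees of irrationality]{Unirational varieties and Fano manifolds with superpolynomial degree of irrationality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct unirational varieties of dimension $3r$ whose degree of irrationality is exactly $2^r$, and we prove that a very general $n$-dimensional intersection of $\lfloor n/2 \rfloor$ cubics, which is a Fano manifold, has degree of irrationality at least $2^{\sqrt{n}/16-2}$.
Both results are stable under products with projective spaces.
The proof uses reduction modulo $2$ and de Rham--Witt forms of order $2^r$.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

The degree of irrationality $\irr(X)$ of a complex variety $X$ of dimension $n$ is the least degree of a dominant rational map $X \ratmap \mbP^n$.
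Its stable version is
\[
\sirr(X) = \min_{a \ge 0} \irr(X \times \mbP^a) \le \irr(X).
\]
The usual lower bounds for these invariants come from the positivity of the canonical bundle (see \cite{BDELU} and the survey \cite{CM}).
For complete intersections, Bastianelli, De Poi, Ein, Lazarsfeld and Ullery \cite[Problem 4.1]{BDELU} asked for bounds that are multiplicative in the degrees of the equations.
Chen, Church and Zhao \cite{CCZ} obtained such bounds when the degrees are large compared with the dimension.

Much less is known for rationally connected varieties, which carry no holomorphic forms.
The first examples with $\irr \ge 4$ are due to Chen and Stapleton \cite{CS}.
Using Koll\'ar's reduction to characteristic $p$ \cite{Kol}, they proved that a very general Fano hypersurface of fixed index and large dimension $n$ has $\irr \ge \sqrt{n}/4$, and they suggested that a linear bound might hold.
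Their method was extended to complete intersections by Braune and Yoshino \cite{BY} and was sharpened by Fiammengo \cite{Fia}.
It excludes inseparable maps by considering only maps of degree less than $p$, and $p$ is at most the degree of one of the equations.
It therefore cannot give more than a linear bound, and to our knowledge no rationally connected $n$-fold with $\irr > n+1$ was known.
This leaves the following question open.

\begin{Question} \label{q:poly}
Is the degree of irrationality of rationally connected varieties, or at least of Fano manifolds, bounded by a polynomial in the dimension?
\end{Question}

We answer both parts in the negative.
In the first theorem the varieties are explicit and the invariant is computed exactly.

\begin{Thm} \label{thm:conic}
Let $r \ge 1$ and $\eps = \prod_{i=1}^{2r} (t_i^{4^r} - t_i)$.
Let $X_r$ be a smooth projective complex variety birational to the fiber product over $\mbA^{2r}$ of the $r$ conic bundles
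\begin{equation} \label{eq:conic}
z_j^2 + t_{2j-1} x_j^2 + t_{2j} y_j^2 + \eps\, x_j y_j = 0, \qquad j = 1,\dots,r.
\end{equation}
Then $X_r$ is unirational of dimension $3r$, and
\[
\irr(X_r) = \sirr(X_r) = 2^r.
\]
In particular, for every $n \ge 3$ there is a unirational $n$-fold with degree of irrationality $2^{\lfloor n/3 \rfloor}$.
\end{Thm}

Here the fiber product is taken over the open set where the conics are smooth.
The second theorem gives a bound that is exponential in $c/\sqrt{n}$ for complete intersections of codimension $c$, including those in the Fano range.

\begin{Thm} \label{thm:ci}
Let $X \subset \mbP^{n+c}_{\mbC}$ be a very general complete intersection of dimension $n \ge 1$ and type $(d_1,\dots,d_c)$, with all $d_j \ge 3$.
Then
\[
\sirr(X) \ge 2^r, \qquad \text{where } r = \left\lfloor \frac{\min \{c, 4n\}}{8 \sqrt{n}} \right\rfloor.
\]
In particular, for $n \ge 3$ a very general $n$-dimensional intersection of $\lfloor n/2 \rfloor$ cubics is a Fano manifold of Picard number $1$ with $\irr \ge 2^{\sqrt{n}/16 - 2}$.
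\end{Thm}

``Very general'' means that the coefficients of the equations are algebraically independent over $\mbQ$.
We do not know whether the growth for Fano manifolds is in fact exponential in $n$.

Our argument builds on several known ideas.
Differential forms on a reduction modulo $p$ were introduced by Koll\'ar \cite{Kol}.
Totaro \cite{Tot} combined them with the specialization of zero-cycles of Voisin \cite{Voi} and Colliot-Th\'el\`ene and Pirutka \cite{CTP}, and Chatzistamatiou and Levine \cite{CL} lifted them to the de Rham--Witt complex in order to bound torsion orders.
It was asked at the end of \cite{BDELU} whether methods of this kind apply to measures of irrationality.
Separating the points of a fiber by means of traces of forms is the technique of \cite{BDELU, CS}.
From Schreieder \cite{Sch} we take the idea of replacing a resolution of singularities by the vanishing of a symbol along the boundary, and from \cite{LS, LZ} that of working with an open part of the special fiber.

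The new ingredient is a supply of forms of order $2^r$ on a variety of dimension linear in $r$, large enough to separate $2^r$ points.
A form of order $2^r$ survives the trace along any purely inseparable map of degree less than $2^r$.
Thus the characteristic no longer limits the bound.

The paper is organized as follows.
In Section \ref{sec:const} we construct models of the varieties over the $2$-adic numbers and verify a condition on K\"ahler differentials along their boundary.
In Section \ref{sec:red} we turn a map of low degree into a zero-cycle in characteristic $2$.
Section \ref{sec:drw} collects what we need about de Rham--Witt forms.
In Section \ref{sec:pairing} we pair these forms with zero-cycles and prove the theorems.

\section{Construction of the models} \label{sec:const}

Let $k = \overline{\mbF}_2$, let $R = W(k)$, and let $K$ be the fraction field of $R$.
The field $\overline{K}$ is abstractly isomorphic to $\mbC$.
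A \emph{function field} is a finitely generated extension of $k$.
Differentials are always taken over $k$.

Given integers $m \ge r \ge 1$, we put
\[
q = 4^r, \qquad \varphi_i = t_i^q - t_i, \qquad \eps = \varphi_1 \cdots \varphi_m, \qquad B = \Spec k[t_1,\dots,t_m,1/\eps].
\]
Note that $d\varphi_i = dt_i$ in characteristic $2$.

A \emph{geometric DVR} is a discrete valuation ring $\mcO$ essentially of finite type over $k$.
We always write $L$, $\kappa$, $v$ and $\pi$ for its fraction field, residue field, valuation and a uniformizer.
Since $k$ is perfect, $\mcO$ is a localization of a smooth $k$-algebra.
The module
\[
\Omega^{\log}_{\mcO} = \Omega^1_{\mcO} + \mcO \dlog \pi \subset \Omega^1_L
\]
is free, and $\Omega^{\log}_{\mcO} \otimes \kappa = \Omega^1_{\kappa} \oplus \kappa \dlog \pi$.
For $y \in L^*$ we have $\dlog y \in \Omega^{\log}_{\mcO}$, and so $dy \in \pi^{v(y)} \Omega^{\log}_{\mcO}$.

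\begin{Def} \label{def:model}
A \emph{model of level $r$} of a complex variety $X$ consists of the following data.
\begin{enumerate}
\item A projective $R$-scheme $\mcX$ with geometrically integral generic fiber, such that $\mcX_{\overline{K}}$ is birational to $X$ under some isomorphism $\overline{K} \cong \mbC$.
\item A nonempty open subscheme $U \subset \mcX_k$ along which $\mcX$ is smooth over $R$.
\item An integer $m \ge r$ and a smooth morphism $t = (t_1,\dots,t_m) \colon U \to B$.
\end{enumerate}
These data are subject to the following condition.
\begin{itemize}
\item[$(*)$] Let $\mcO$ be a geometric DVR and let $\Spec L \to U$ be a $k$-morphism which does not extend to $\Spec \mcO$ and for which $t_1,\dots,t_m \in \mcO$.
Then the images of $\dlog \varphi_1, \dots, \dlog \varphi_m$ in $\Omega^{\log}_{\mcO} \otimes \kappa$ span a subspace of dimension at most $m - r$.
\end{itemize}
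\end{Def}

In the situation of $(*)$ we have $v(\varphi_i) \ge 0$ for all $i$.
No assumption is made on $\mcX_k \setminus U$.

\begin{Lem} \label{lem:conic}
The variety $X_r$ has a model of level $r$.
\end{Lem}

\begin{proof}
Take $m = 2r$ and $\Delta = \prod_j (\eps^2 - 4 t_{2j-1} t_{2j})$.
The equations \eqref{eq:conic} define a product $\mcX^{\circ}$ of $r$ smooth conics over $\Spec R[t_1,\dots,t_m,1/\Delta]$.
The special fiber of this base is $B$.
Let $\mcX$ be the closure of $\mcX^{\circ}$ in $\mbP^m_R \times (\mbP^2_R)^r$, and let $U = \mcX^{\circ}_k$.
It remains to check $(*)$.

Since $U \to B$ is proper and the given point does not extend, we have $v(\eps) > 0$.
Fix $j$ and choose homogeneous coordinates $x = x_j$, $y = y_j$, $z = z_j$ in $L$.
By \eqref{eq:conic}, $(x,y) \ne (0,0)$.
Differentiating \eqref{eq:conic} in characteristic $2$ gives
\begin{equation} \label{eq:relconic}
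x^2 \varphi_{2j-1} \dlog \varphi_{2j-1} + y^2 \varphi_{2j} \dlog \varphi_{2j} = d(\eps x y).
\end{equation}
Let $\mu = \min \{ v(x^2 \varphi_{2j-1}), v(y^2 \varphi_{2j}) \}$.
If $xy \ne 0$, then
\[
\mu \le v(xy) + \tfrac{1}{2} v(\varphi_{2j-1} \varphi_{2j}) \le v(xy) + \tfrac{1}{2} v(\eps) < v(\eps x y).
\]
So in all cases the right side of \eqref{eq:relconic} lies in $\pi^{\mu+1} \Omega^{\log}_{\mcO}$.
Dividing by $\pi^{\mu}$, we obtain a nontrivial linear relation between $\dlog \varphi_{2j-1}$ and $\dlog \varphi_{2j}$ in $\Omega^{\log}_{\mcO} \otimes \kappa$.
The $r$ relations involve disjoint pairs of indices, so they are independent.
\end{proof}

We turn to complete intersections.
Let $n$, $c$ and $r$ be as in Theorem \ref{thm:ci}, and assume $r \ge 1$.
Put
\[
b = \lfloor \sqrt{n} \rfloor, \qquad m = b + 2r.
\]
From $8r\sqrt{n} \le 4n$ we get $2r \le b$, and hence $m \le 2b \le b^2 \le n$.
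Since $n \le b^2 + 2b$, we have $n - m < b(b+1)$.
We can therefore write
\[
n - m = b_0 + b_1 + \dots + b_b, \qquad 0 \le b_g \le b.
\]
For each $g = 0,\dots,b$ we introduce a group of variables $y_{g,1}, \dots, y_{g,r+b_g}$, and we set $y_{g,0} = 1$.
Let $V$ be the affine $k$-scheme in the variables $t_i$ and $y_{g,i}$ defined by
\begin{equation} \label{eq:hankel}
\sum_{i=0}^{r+b_g} t_{i+j}\, y_{g,i}^2 = \eps^2 y_{g,j}, \qquad 0 \le g \le b, \quad 1 \le j \le r.
\end{equation}
The indices make sense because $1 \le i + j \le 2r + b = m$.
Let $U = (\eps \ne 0) \subset V$.

\begin{Lem} \label{lem:hankel}
The scheme $U$ is nonempty of dimension $n$, and the projection $t \colon U \to B$ is smooth and satisfies $(*)$.
\end{Lem}

\begin{proof}
The Jacobian matrix of \eqref{eq:hankel} with respect to the $y_{g,j}$ with $1 \le j \le r$ is $\eps^2$ times the identity.
Thus $U \to B$ is smooth of relative dimension $\sum b_g = n - m$.
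Fix a point of $B(k)$ and set $y_{g,i} = 0$ for $i > r$.
The equations of the $g$th group then say that an \'etale endomorphism of $\mathbb{G}_a^r$ takes a prescribed value.
Such an endomorphism is surjective, so $U \ne \emptyset$.

Consider an $L$-point as in $(*)$.
As it does not extend, either $v(\eps) > 0$ or some $y_{g,i}$ is not in $\mcO$.
In the second case we fix such a $g$, and otherwise we fix any $g$.
Write $y_i = y_{g,i}$ for $0 \le i \le r + b_g$, and $y_i = 0$ for all other integers $i$.
Let $\mu = \min_i v(y_i)$, and let $i_0$ be the largest index at which this minimum is attained.
We have $\mu \le 0$ because $y_0 = 1$, and $v(\eps) - \mu > 0$ by the choice of $g$.

Differentiating \eqref{eq:hankel} and dividing by $y_{i_0}^2$, we obtain for $j = 1,\dots,r$
\begin{equation} \label{eq:relhankel}
\sum_{l=1}^m A_{jl} \dlog \varphi_l = \frac{\eps^2\, dy_j}{y_{i_0}^2} \in \pi^{2v(\eps) - \mu}\, \Omega^{\log}_{\mcO},
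\end{equation}
where $A_{jl} = (y_{l-j}/y_{i_0})^2 \varphi_l \in \mcO$.
The $r \times r$ matrix with entries $(y_{i_0 + j' - j}/y_{i_0})^2$, $1 \le j,j' \le r$, is triangular modulo $\pi$ with ones on the diagonal.
Hence the minor of $A = (A_{jl})$ on the columns $i_0 + 1, \dots, i_0 + r$ has valuation $\sum_{j'} v(\varphi_{i_0+j'}) \le v(\eps)$.

It follows that the Smith normal form of $A$ is $A = P\,(D \mid 0)\,Q$, with $P \in \mathrm{GL}_r(\mcO)$, $Q \in \mathrm{GL}_m(\mcO)$ and $D = \operatorname{diag}(\pi^{e_1},\dots,\pi^{e_r})$, where
\[
e_j \le v(\eps) < 2 v(\eps) - \mu .
\]
By \eqref{eq:relhankel}, the first $r$ rows of $Q$ are linear relations among the $\dlog \varphi_l$ in $\Omega^{\log}_{\mcO} \otimes \kappa$.
They are independent because $Q$ is invertible.
\end{proof}

The degree of $\eps$ is exponential in $r$, but $\eps$ can be computed with few multiplications.
This is what allows us to stay in the Fano range.

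\begin{Lem} \label{lem:ci}
If $r \ge 1$, the complete intersection $X$ of Theorem \ref{thm:ci} has a model of level $r$.
\end{Lem}

\begin{proof}
We embed $V$ in a larger affine space.
First we add the $2rm$ coordinates $t_i^{2^l}$, $1 \le l \le 2r$, each defined as the square of the previous one.
The $\varphi_i$ are linear in the resulting coordinates.
Next we add the $m$ coordinates
\[
\varphi_1 \varphi_2, \quad \varphi_1 \varphi_2 \varphi_3, \quad \dots, \quad \varphi_1 \cdots \varphi_m = \eps, \quad \eps^2.
\]
Each new coordinate is defined by one quadratic equation, and the equations \eqref{eq:hankel} become cubic.
The total number of equations is
\[
c_0 = (2r+1) m + r(b+1) \le 5rb + 2b + r \le 8rb \le c.
\]
We add $c - c_0$ further coordinates and set them equal to zero.
Then $V \subset \mbA^{n+c}_k$ is defined by polynomials $f_1,\dots,f_c \in \mbF_2[u_1,\dots,u_{n+c}]$ of degree at most $3$, whose Jacobian matrix has rank $c$ along $U$.

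Choose forms $G_j \in \mbZ_2[u_0,\dots,u_{n+c}]$ of degree $d_j$ that reduce modulo $2$ to $u_0^{d_j} f_j(u_1/u_0,\dots,u_{n+c}/u_0)$.
Each residue class in $\mbZ_2$ is uncountable, so we can take all their coefficients to be algebraically independent over $\mbQ$.
Let $\mcX = (G_1 = \dots = G_c = 0) \subset \mbP^{n+c}_R$.
There is an isomorphism $\overline{K} \cong \mbC$ that sends the coefficients of the $G_j$ to those of the equations of $X$, and it identifies $\mcX_{\overline{K}}$ with $X$.
The open subscheme $(u_0 \ne 0)$ of $\mcX_k$ is $V$, and $\mcX$ is smooth over $R$ along $U$ by the Jacobian criterion.
We conclude by Lemma \ref{lem:hankel}.
\end{proof}

\section{Proof of the main theorems} \label{sec:proof}

Throughout this section $X$ is a complex variety with a model $(\mcX, U, t)$ of level $r$.
Our goal is to show that $\sirr(X) \ge 2^r$.

\subsection{Reduction modulo $2$} \label{sec:red}

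For a field $F \supset k$, we call a zero-cycle on $U_F$ \emph{constant} if it is the base change of a zero-cycle on $U$.
We write $t_*$ for the push-forward of zero-cycles from $U_F$ to $B_F$.

\begin{Lem} \label{lem:red}
Let $\delta = \sirr(X)$.
There are a function field $F$ and an effective zero-cycle $z$ on $U_F$ with the following properties.
\begin{enumerate}
\item $\deg z \le \delta$.
\item $z$ is rationally equivalent on $U_F$ to a constant cycle.
\item The support of $t_* z$ contains a point whose residue field $E$ is purely inseparable over $F$ and satisfies $dt_1 \wedge \dots \wedge dt_m \ne 0$ in $\Omega^m_E$.
\end{enumerate}
\end{Lem}

\begin{proof}
We replace $K$ by a finite extension and $R$ by its valuation ring, which does not change $k$.
We may then assume that there is a dominant map $\mcX_K \times \mbP^a \ratmap \mbP^N_K$ of degree $\delta$.
Let $\mcF \subset \mcK$ be the corresponding extension of fields of rational functions.
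The push-forward of the fundamental cycle under $\Spec \mcK \to \mcX_{\mcF}$ is an effective zero-cycle $\zeta$ of degree $\delta$.
It is the restriction of an $N$-cycle on $\mcX_K \times \mbP^N$ to the generic fiber over $\mbP^N$.
By the projective bundle formula
\[
\CH_N(\mcX_K \times \mbP^N) = \bigoplus_i \CH_i(\mcX_K) \times [\mbP^{N-i}],
\]
the cycle $\zeta$ is rationally equivalent to the base change of a zero-cycle $\zeta_0$ on $\mcX_K$.

Let $U_1$ be a component of $U$.
The local ring $S'$ of $\mcX \times \mbP^a$ at the generic point of $U_1 \times \mbP^a$ is a discrete valuation ring with fraction field $\mcK$.
Then $S = S' \cap \mcF$ is a discrete valuation ring that dominates $R$ and has fraction field $\mcF$.
Its residue field $F$ is a subfield of finite index in $k(U_1 \times \mbP^a)$, so it is a function field.

We apply the specialization homomorphism $\CH_0(\mcX_{\mcF}) \to \CH_0(\mcX_F)$ of the $S$-scheme $\mcX_S$, see \cite[\S 20.3]{Ful}.
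It takes a closed point to the special fiber of its closure, and this closure is finite and flat over $S$.
So $\zeta$ specializes to an effective cycle of degree $\delta$, and the base change of $\zeta_0$ specializes to a cycle defined over $k$.
The restriction $z$ of the specialization of $\zeta$ to $U_F$ satisfies (1) and (2).

The morphism $\Spec S' \to \mcX_S$ sends the generic point to the support of $\zeta$ and the closed point into $U_F$.
Hence the support of $t_* z$ contains a point $P_0$ whose residue field $E_0$ is the subfield $F(t_1,\dots,t_m)$ of $k(U_1 \times \mbP^a)$.
Since $U_1 \times \mbP^a \to B$ is smooth, the form $dt_1 \wedge \dots \wedge dt_m$ is nonzero over $k(U_1 \times \mbP^a)$, and therefore over $E_0$.

Finally, let $F'/F$ be the Galois closure of the maximal separable subextension of $E_0/F$.
The residue field of any point of $B_{F'}$ above $P_0$ is purely inseparable over $F'$ and separable over $E_0$.
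Replacing $F$ by $F'$ and $z$ by $z_{F'}$, we obtain (3) as well.
\end{proof}

\subsection{De Rham--Witt forms} \label{sec:drw}

For a smooth $k$-scheme or a localization of one, let $W_r \Omega^{\bullet}$ be the de Rham--Witt complex of length $r$ \cite{Ill}.
It is a functorial, strictly anticommutative differential graded algebra, it is killed by $2^r$, and $W_1 \Omega^{\bullet} = \Omega^{\bullet}$.
We write $[a]$ for the Teichm\"uller lift of $a$, and $\dlog [a] = [a]^{-1} d[a]$.
We use the following facts, in which $E$ and $F$ are function fields.

\begin{itemize}
\item[(W1)] For a geometric DVR, $W_r \Omega^i_{\mcO} \to W_r \Omega^i_L$ is injective.
An element of $W_r \Omega^i_E$ with nonzero image in $\Omega^i_E$ has order exactly $2^r$.
The limit $W \Omega^i_E$ has no $2$-torsion.
See \cite[I.3.4, I.3.5, I.3.9]{Ill}.

\item[(W2)] The Frobenius $\sfF$ and the Verschiebung $\sfV$ of $W \Omega^{\bullet}_E$ satisfy $\sfV \sfF = 2$, $\sfV d = 2 d \sfV$ and $\sfF \dlog [a] = \dlog [a]$.
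The images of $\sfV^r$ and $d \sfV^r$ map to zero in $W_r \Omega^{\bullet}_E$.
See \cite[I.1, I.2]{Ill}.

\item[(W3)] The rule $\{a_1,\dots,a_i\} \mapsto \dlog [a_1] \cdots \dlog [a_i]$ defines an injective homomorphism $K^M_i(E)/2^r \to W_r \Omega^i_E$.
This is the theorem of Bloch, Kato and Gabber \cite[Corollary 2.8]{BK}.

\item[(W4)] The functor $Y \mapsto H^0(Y, W_r \Omega^i)$ is a presheaf with transfers on smooth $k$-schemes (R\"ulling \cite[Theorem B.2.1]{KSY}).
It takes the same value on $Y$ and on $\mbP^1 \times Y$, by the projective bundle formula of Gros \cite[Chapter I, \S 4]{Gros}.
\end{itemize}

We record two formal consequences of (W4), obtained by spreading out to smooth $k$-schemes.
First, for a finite extension $E/F$, the transposed graph gives a trace $\Tr_{E/F} \colon W_r \Omega^i_E \to W_r \Omega^i_F$.
Traces are transitive, and with $\res$ the pull-back from $F$ to $E$ we have
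\begin{equation} \label{eq:trace}
\begin{split}
\Tr_{E/F} \circ \res &= [E:F], \\
\res \circ \Tr_{E/F} &= [E:F] \quad \text{if $E/F$ is purely inseparable}.
\end{split}
\end{equation}
The second formula holds because the cycle of $\Spec (E \otimes_F E)$ is then $[E:F]$ times the diagonal.

Second, let $C$ be a regular proper integral curve over $F$, let $\omega \in H^0(C, W_r \Omega^i)$ and let $g \in F(C)^*$.
Then
\begin{equation} \label{eq:recip}
\sum_{x \in C} \ord_x(g) \Tr_{F(x)/F}\, \omega(x) = 0,
\end{equation}
where $\omega(x) \in W_r \Omega^i_{F(x)}$ is the pull-back of $\omega$ to the closed point $x$.
This is trivial if $g$ is algebraic over $F$.
Otherwise $g \colon C \to \mbP^1_F$ is finite, the transfer $g_* \omega$ is pulled back from $F$, and the left side of \eqref{eq:recip} is the difference of its values at $0$ and $\infty$.

The next lemma converts $r$ linear relations among differentials into divisibility by $2^r$.

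\begin{Lem} \label{lem:corank}
Let $E$ be a function field and $a_1,\dots,a_m \in E^*$.
If $da_1,\dots,da_m$ span a subspace of $\Omega^1_E$ of dimension at most $m - r$, then $\{a_1,\dots,a_m\} \in 2^r K^M_m(E)$.
\end{Lem}

\begin{proof}
By (W3) it suffices to show that $\omega = \dlog [a_1] \cdots \dlog [a_m] \in W \Omega^m_E$ maps to zero in $W_r \Omega^m_E$.
We may assume that $da_1,\dots,da_s$ is a basis of the span, where $s \le m - r$.
For $j > s$ we have $a_j \in E^2(a_1,\dots,a_s)$ by \cite[Theorem 26.5]{Mat}.
Write
\[
a_j = \sum_{e \in \{0,1\}^s} c_{je}^2\, a_1^{e_1} \cdots a_s^{e_s}, \qquad
\tilde{a}_j = \sum_{e \in \{0,1\}^s} [c_{je}]^2 [a_1]^{e_1} \cdots [a_s]^{e_s} \in W(E).
\]
Then $\tilde{a}_j$ is a unit, and
\begin{equation} \label{eq:lift}
\tilde{a}_j^{-1} d \tilde{a}_j \in 2\, W \Omega^1_E + \sum_{i \le s} W(E) \dlog [a_i].
\end{equation}
Moreover $[a_j] = \tilde{a}_j (1 + \sfV x_j)$ for some $x_j \in W(E)$.
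Since $(\sfV x)^l = 2^{l-1} \sfV(x^l)$, the series
\[
\lambda_j = \log (1 + \sfV x_j) = \sum_{l \ge 1} (-1)^{l-1} \frac{2^{l-1}}{l}\, \sfV(x_j^l)
\]
converges in $W(E)$, and $\dlog [a_j] = \tilde{a}_j^{-1} d \tilde{a}_j + d \lambda_j$.

Substitute these expressions into $\omega$ for all $j > s$ and expand.
All the factors are closed, so every term that contains some $d \lambda_j$ is exact.
The remaining term is divisible by $2^{m-s}$, by \eqref{eq:lift} and the identity $(\dlog [a_i])^2 = 0$.
Thus $\omega = 2^r \alpha + d \gamma$ for some forms $\alpha$ and $\gamma$.
By (W2),
\[
2^r \omega = \sfV^r \sfF^r \omega = \sfV^r \omega = 2^r (\sfV^r \alpha + d \sfV^r \gamma).
\]
By (W1) we can cancel $2^r$.
Hence $\omega = \sfV^r \alpha + d \sfV^r \gamma$, which maps to zero in $W_r \Omega^m_E$.
\end{proof}

\subsection{Construction of a pairing with zero-cycles} \label{sec:pairing}

We put
\[
\beta = \dlog [\varphi_1] \cdots \dlog [\varphi_m] \in H^0(B, W_r \Omega^m).
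\]
Its image in $\Omega^m$ is $\eps^{-1} dt_1 \wedge \dots \wedge dt_m$.
For a geometric DVR, we call an element of $W_r \Omega^m_L$ \emph{negligible} if it lies in $W_r \Omega^m_{\mcO}$ and maps to zero in $W_r \Omega^m_{\kappa}$.
The negligible forms are a $W_r(\mcO)$-module.

\begin{Lem} \label{lem:negl}
Let $\mcO$ be a geometric DVR containing a function field $F$, and let $\Spec L \to U$ be a $k$-morphism which does not extend to $\Spec \mcO$.
For every $h \in F[t_1,\dots,t_m]$ of degree less than $2^r$, the form $[h] \beta \in W_r \Omega^m_L$ is negligible.
\end{Lem}

\begin{proof}
\emph{Case 1: some $t_i$ is not in $\mcO$.}
Let $\nu = - \min_i v(t_i) > 0$, and assume that the minimum is attained at $t_1$.
Put $e = 2^r \nu$.
Since $\deg h \le 2^r - 1$, we have $h \pi^e \in \pi \mcO$.
Write $\varphi_1 = t_1^q (1 + \eta)$ with $\eta = t_1^{1-q}$.
As $2^r$ divides $q$, we have $\dlog [\varphi_1] = \dlog [1 + \eta]$.
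Also
\[
v(\eta) = (4^r - 1) \nu \ge 2^{r-1} e.
\]
All components of the Witt vector $[1+\eta] - 1$ lie in $\eta \mcO$, and
\[
[\pi^e] \cdot (w_0,\dots,w_{r-1}) = (\pi^e w_0, \pi^{2e} w_1, \dots, \pi^{2^{r-1} e} w_{r-1}).
\]
Hence $[1+\eta] = 1 + [\pi^e] w$ for some $w \in W_r(\mcO)$, and
\[
\dlog [\varphi_1] = [\pi^e] \, [1+\eta]^{-1} \bigl( dw + e\, w \dlog [\pi] \bigr).
\]
The subring $\Lambda = W_r \Omega^{\bullet}_{\mcO} + \dlog [\pi] \cdot W_r \Omega^{\bullet}_{\mcO}$ of $W_r \Omega^{\bullet}_L$ contains $\dlog [y]$ for all $y \in L^*$.
Therefore
\[
[h] \beta \in [h \pi^e] \Lambda \subset [\pi] \Lambda = [\pi] \, W_r \Omega^{\bullet}_{\mcO} + d[\pi] \cdot W_r \Omega^{\bullet}_{\mcO},
\]
and $[h]\beta$ is negligible.

\emph{Case 2: all $t_i$ are in $\mcO$.}
Then $h \in \mcO$, so it is enough to show that $\beta$ is negligible.
For $y = \pi^l u$ with $u \in \mcO^*$, put $\ini(y) = T^l \bar{u} \in \kappa(T)^*$, where $T$ is an indeterminate.
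The $\kappa$-linear map $\Omega^{\log}_{\mcO} \otimes \kappa \to \Omega^1_{\kappa(T)}$ with $\dlog \pi \mapsto \dlog T$ sends $\dlog y$ to $\dlog \ini(y)$.
By $(*)$ and Lemma \ref{lem:corank},
\[
\{ \ini(\varphi_1), \dots, \ini(\varphi_m) \} \in 2^r K^M_m(\kappa(T)).
\]

Let $I \subset K^M_m(L)$ be the subgroup generated by the symbols whose first entry lies in $1 + \pi \mcO$.
The specialization map attached to $\pi$ and the tame symbol give an exact sequence \cite[Proposition 7.1.7]{GS}
\[
0 \to I \to K^M_m(L) \to K^M_m(\kappa) \oplus K^M_{m-1}(\kappa) \to 0.
\]
The image of a symbol depends only on the valuations and the leading coefficients of its entries.
So $\{\varphi_1,\dots,\varphi_m\}$ has the same image as $\{ \ini(\varphi_1), \dots, \ini(\varphi_m) \}$ has under the corresponding map for the $T$-adic valuation.
This image is divisible by $2^r$, and hence
\[
\{\varphi_1,\dots,\varphi_m\} \in 2^r K^M_m(L) + I.
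\]

The group $1 + \pi \mcO$ is generated by the elements $1 - \pi u$ with $u \in \mcO^*$, and $\{1 - \pi u, \pi\} = - \{1 - \pi u, u\}$.
It follows that $I$ is generated by the symbols $\{u_1,\dots,u_m\}$ with all $u_i \in \mcO^*$ and $\bar{u}_1 = 1$.
The form $\dlog [u_1] \cdots \dlog [u_m]$ of such a symbol is negligible, and $2^r K^M_m(L)$ maps to zero in $W_r \Omega^m_L$.
Thus $\beta$ is negligible.
\end{proof}

Let $F$ be a function field and $h \in F[t_1,\dots,t_m]$.
For a zero-cycle $z = \sum \mu_x x$ on $U_F$ or on $B_F$ we define
\[
\langle z, h \rangle = \sum_x \mu_x \Tr_{F(x)/F} \bigl( [h(x)] \, \beta(x) \bigr) \in W_r \Omega^m_F.
\]
By \eqref{eq:trace} and the transitivity of traces, $\langle z, h \rangle = \langle t_* z, h \rangle$ for every zero-cycle $z$ on $U_F$.

\begin{Lem} \label{lem:pairing}
If $\deg h < 2^r$ and $z$ is rationally equivalent on $U_F$ to a constant cycle, then $\langle z, h \rangle = 0$.
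\end{Lem}

\begin{proof}
The form $\beta$ vanishes at every $k$-point of $U$, because every element of $k^*$ is a $2^r$th power.
So constant cycles pair to zero.

Let $C^{\circ}$ be the normalization of an integral closed curve in $U_F$, and let $g \in F(C^{\circ})^*$.
We have to show that the push-forward of the divisor of $g$ on $C^{\circ}$ pairs to zero.
Let $C$ be the regular proper model of $C^{\circ}$, and let $\omega$ be the pull-back of $[h] \beta$, which is regular on $C^{\circ}$.
If $x \in C \setminus C^{\circ}$, then $\Spec F(C) \to U$ does not extend to $\mcO_{C,x}$, since $C^{\circ} \to U_F$ is finite.
By Lemma \ref{lem:negl}, $\omega$ is regular at $x$ and $\omega(x) = 0$.
Hence \eqref{eq:recip} applies to $\omega$ and gives
\[
\sum_{x \in C^{\circ}} \ord_x(g) \Tr_{F(x)/F}\, \omega(x) = 0.
\]
By \eqref{eq:trace}, this is the required equality.
\end{proof}

\begin{Prop} \label{prop:main}
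If $X$ has a model of level $r$, then $\sirr(X) \ge 2^r$.
\end{Prop}

\begin{proof}
Suppose that $\delta = \sirr(X) < 2^r$, and take $F$ and $z$ as in Lemma \ref{lem:red}.
Write $t_* z = \sum_{i=1}^l \mu_i P_i$, where the $P_i$ are distinct closed points of $\mbA^m_F$ and $\mu_i > 0$.
We let $P_1$ be the point of Lemma \ref{lem:red}(3) and $E$ its residue field.
We have $\sum \mu_i [F(P_i):F] \le \delta$.

The algebra $\prod_i F(P_i)$ is a quotient of $F[t_1,\dots,t_m]$ of dimension at most $\delta$.
The images of the polynomials of degree at most $j$ increase strictly with $j$ until they fill this algebra.
So there is a polynomial $h$ of degree less than $\delta$ with $h(P_1) = 1$ and $h(P_i) = 0$ for $i > 1$.
By Lemma \ref{lem:pairing},
\[
0 = \langle z, h \rangle = \mu_1 \Tr_{E/F}\, \beta(P_1).
\]
We pull this equality back to $E$.
Since $E/F$ is purely inseparable, \eqref{eq:trace} yields
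\[
\mu_1 [E:F] \, \beta(P_1) = 0 \quad \text{in } W_r \Omega^m_E.
\]
The image of $\beta(P_1)$ in $\Omega^m_E$ is $\eps^{-1} dt_1 \wedge \dots \wedge dt_m \ne 0$, so $\beta(P_1)$ has order $2^r$ by (W1).
Thus $2^r$ divides $\mu_1 [E:F]$.
This is impossible, because $0 < \mu_1 [E:F] \le \delta < 2^r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conic}]
Lemma \ref{lem:conic} and Proposition \ref{prop:main} give $\sirr(X_r) \ge 2^r$.
The projections $(x_j : y_j : z_j) \mapsto (x_j : y_j)$ define a map $X_r \ratmap \mbA^{2r} \times (\mbP^1)^r$ of degree $2^r$, so $\irr(X_r) \le 2^r$.

After the base change $t_{2j-1} = - s_j^2$, $1 \le j \le r$, the $j$th conic has the point $(x_j : y_j : z_j) = (1 : 0 : s_j)$.
The pulled back variety is therefore rational, and $X_r$ is unirational.
For the last assertion, take $X_r \times \mbP^{n-3r}$ with $r = \lfloor n/3 \rfloor$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ci}]
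The bound is trivial for $r = 0$, and for $r \ge 1$ it follows from Lemma \ref{lem:ci} and Proposition \ref{prop:main}.
Now let $n \ge 3$, $c = \lfloor n/2 \rfloor$ and $d_1 = \dots = d_c = 3$.
Then $\omega_X^{-1} = \mcO_X(n + 1 - 2c)$ is ample, and $X$ has Picard number $1$ by the Lefschetz theorem.
Finally $r = \lfloor c/(8\sqrt{n}) \rfloor > \sqrt{n}/16 - 2$.
\end{proof}

\end{document}
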